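\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\out}{out}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal{E}}

\title{Minimum Cuts in Surface Graphs of Any Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give two deterministic algorithms for minimum $(s,t)$-cuts with arbitrary non-negative real edge weights. For an undirected $n$-vertex graph embedded on an orientable surface of genus $g\ge1$, the first runs in $O(g^{13}n\log^4 n)$ time. Earlier near-linear algorithms for real weights were exponential in $g$. This result answers a question of Chambers, Erickson, Fox, and Nayyeri.

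The second algorithm runs in $(n+g)^{1+o(1)}$ time, which is optimal up to a subpolynomial factor for every genus. It does not need the embedding: it finds a minimum $(s,t)$-cut in any directed graph with $m$ edges using $m^{1+o(1)}$ arithmetic operations, where the best previous bound independent of the weights was essentially $O(mn)$. With randomization, it also finds a maximum flow.
\end{abstract}

\section{Introduction}

In a planar graph, a minimum $(s,t)$-cut can be found in near-linear time whatever the edge weights are. On other surfaces, the known fast algorithms require either integer weights with few bits or very small genus. Chambers, Erickson, Fox, and Nayyeri~\cite{cefn} handle real weights in undirected graphs of genus $g$ in $g^{O(g)}n\log\log n$ or $2^{O(g)}n\log n$ time, but these bounds stop being subquadratic once $g$ exceeds a constant multiple of $\log n$. They put forward two competing conjectures: that $O(g^c n\operatorname{polylog} n)$ time suffices for some constant $c$, or that every subquadratic algorithm must depend exponentially on the genus.

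This paper decides in favor of polynomial dependence. We compute a minimum $(s,t)$-cut, together with a maximum flow, in $O(g^{13}n\log^4 n)$ time. We then remove the dependence on topology altogether, at the price of a subpolynomial factor, by computing a minimum $(s,t)$-cut in an \emph{arbitrary} directed graph with $m$ edges in $m^{1+o(1)}$ time. Both algorithms are deterministic and exact, and their running times do not depend on the weights.

We do not improve every case. For constant genus, the algorithms of~\cite{cefn} remain faster by a polylogarithmic factor. Also, our exponent $13$ is not small; a factor $g^8$ is inherited from a subroutine for integer weights.

\subsection{Past results}

\subsubsection*{Planar and surface graphs}

Minimum $(s,t)$-cuts can be computed in $O(n\log\log n)$ time in undirected planar graphs~\cite{insw} and in $O(n\log n)$ time in directed planar graphs~\cite{bk}. Borradaile et al.~\cite{msms} compute planar maximum flows with any number of sources and sinks in $O(n\log^3 n)$ time. For genus $g$, Chambers, Erickson, and Nayyeri~\cite{cen} compute maximum flows in $O(g^8n\log^2n\log^2C)$ time when the capacities are integers with sum $C$, and in $g^{O(g)}n^{3/2}$ time when they are real. The algorithms of~\cite{cefn} solve the more general problem of finding a lightest subgraph in a $\mathbb Z_2$-homology class. That problem is NP-hard, so a polynomial bound has to come from a different approach.

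\subsubsection*{General graphs}

For integer capacities at most $C$, maximum flows can be computed in $m^{1+o(1)}\log C$ time~\cite{cklpps}, even deterministically~\cite{det}. For real capacities the best bound has been $O(mn)$~\cite{krt,orlin13}, or $O(n^2/\log n)$ in sparse graphs~\cite{orlin13}. Dadush, Orlin, Sidford, and V\'egh~\cite{dosv} describe an $O((mn)^{1-\eps})$ bound as a long-standing open problem. They obtain time $m^{1+o(1)}D$ for graphs of tree-depth $D$, which is about $g^{1/2}n^{3/2+o(1)}$ on surfaces. \emph{Global} minimum cuts, the other subject of~\cite{cefn}, can now be found in near-linear time in all undirected graphs~\cite{karger,hlrw}, so we do not consider them.

\subsubsection*{Related techniques}

Both of our algorithms follow the principle of Tardos~\cite{tardos} and Orlin~\cite{orlin93,orlin13} that an approximate solution reveals arcs that no minimum cut can use. The first also uses dual potentials in the manner of Hassin~\cite{hassin}, and it measures progress by a growing precedence relation, as Iwata, Fleischer, and Fujishige~\cite{iff} do for submodular minimization. The embedded residual graph of an exact maximum flow was used to count minimum cuts by Chambers, Fox, and Nayyeri~\cite{cfn}.

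The second algorithm is an $\ell_1$ interior-point method~\cite{cklpps}, and it relies on the dynamic minimum-ratio cycle data structure of Chen et al.~\cite{cklmp}; see also~\cite{kmps}. Those authors contract arcs with large flow to maintain strong components, and Becker et al.~\cite{bkm} also contract arcs inside an interior-point method. Liu~\cite{liu} uses the dual potentials that exist when the data structure finds no cycle. Our descent routine is related to relaxed greedy approximation~\cite{jones}, and we iterate it on residual demands as Sherman does~\cite{sherman}.

\subsection{New results and organization}

In Section~\ref{sec:skeleton}, we cut the surface into disks along $O(g)$ directed paths that a minimum cut can cross in only one direction. If each disk is bounded by at most two such paths, then polynomially many (in $g$) planar flows and integer flows solve the problem exactly. We force every disk into this form by adding artificial paths. Either the artificial paths cause no error, or an approximate flow at the scale of the error exposes a genuine path that simplifies a disk. The result is Theorem~\ref{thm:surface}.

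In Section~\ref{sec:descent}, we develop a local method for convex flow problems, whose running time depends on the progress it makes and not on the size of the graph.

In Section~\ref{sec:general}, we use this method to pass through all scales of the weights. Scaling algorithms such as~\cite{orlin13,dosv} spend most of their time maintaining reachability among the arcs that are already settled. We maintain a single interior point instead, and we show that the cost of moving it to the next scale is paid for by a decrease in a barrier function whose total range is $O(m\log m)$. The result is Theorem~\ref{thm:general}.

\section{Notation and Terminology}

Running times count arithmetic operations and comparisons on real numbers at unit cost. We do not use the floor function.

\subsection{Graphs and surfaces}

Each edge consists of two opposite \emph{darts}. All embeddings are cellular, lie on closed orientable surfaces, and are given by rotation systems. A simple graph with $n$ vertices and genus $g$ has $m=O(n+g)$ edges. The genus of a connected subgraph is the genus of the rotation system that it inherits. A curve \emph{crosses the dart} $u\to v$ when it passes through that edge with $u$ on its left.

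\subsection{Flows}

A \emph{network} has a capacity in $[0,\infty]$ on each dart. In an undirected graph, both darts of an edge have its weight as their capacity. We write $\OPT$ for the minimum capacity of an $(s,t)$-cut, which will always be finite.

A \emph{pseudoflow} $h$ is an antisymmetric function on darts, and $\out_h(v)$ is its net outflow at $v$. The \emph{error} of $h$ is
\[
\max\{0,\OPT-\out_h(s)\}+\sum_{v\ne s,t}|\out_h(v)|.
\]
A \emph{flow} $f$ is a pseudoflow that obeys the capacities and has zero outflow except at $s$ and $t$. We put $\gap(f)=\OPT-\out_f(s)$.

A dart is \emph{abundant} for $f$ if its residual capacity exceeds $\gap(f)$. The residual capacities of the darts in a minimum cut sum to $\gap(f)$, so no minimum cut contains an abundant dart. In particular, making abundant darts infinite does not change $\OPT$.

We use three known algorithms for networks with $m$ edges.
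\begin{itemize}
\item All directed cycles in a pseudoflow can be canceled in $O(m\log m)$ time~\cite{st}.
\item In a planar network, a maximum flow from any set of sources to any set of sinks can be computed in $O(m\log^3m)$ time~\cite{msms}.
\item In a network of genus $g\ge1$ with integer dart capacities summing to $C$, a maximum flow can be computed in $O(g^8m\log^2m\log^2C)$ time~\cite{cen}.
\end{itemize}

\subsection{Repairing and refining flows}

\begin{lemma}\label{lem:repair}
Let $f$ be a flow, and let $h$ be a pseudoflow that exceeds capacity only on darts abundant for $f$. In $O(m\log m)$ time we can compute a flow whose gap is at most the error of $h$, and for which every dart abundant for $f$ is still abundant.
\end{lemma}

\begin{proof}
Cancel the cycles in $h-f$. With two sweeps in topological order, discard the flow that starts at a vertex other than $s$ or ends at a vertex other than $t$. The remainder $\Delta$ is a sum of simple paths from $s$ to $t$. It lies between $0$ and $h-f$ on every dart, and its value $\nu$ is at least $\gap(f)$ minus the error of $h$.

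The sum $f+\Delta$ is a flow if abundant darts are made infinite, so $\nu\le\gap(f)$. Adding $\Delta$ lowers each residual capacity by at most $\nu$ and lowers the gap by exactly $\nu$. Thus abundant darts stay abundant, and in particular their capacities are obeyed.
\end{proof}

\begin{lemma}\label{lem:refine}
Given a flow $f$ in a network of genus $g\ge 1$, in $O(g^8m\log^4m)$ time we can either verify that $f$ is maximum, or compute a flow $f'$ and a number $\tau$ with $\gap(f')\le\tau\le\gap(f)/m^4$. Every dart abundant for $f$ is abundant for $f'$.
\end{lemma}

\begin{proof}
Let $\beta$ be the largest bottleneck capacity of a residual path from $s$ to $t$. Then $\beta\le\gap(f)\le m\beta$. If $\beta>0$, truncate all residual capacities at $m\beta$, and round them down to multiples of $\beta/m^5$ by binary search. The maximum residual flow value drops by at most $\tau=\beta/m^4$. Solve this integer instance, cancel cycles in the solution, and add it to $f$. Abundance is preserved as in Lemma~\ref{lem:repair}.
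\end{proof}

We call this operation \emph{refining} $f$. After refining, we \emph{mark} every dart with residual capacity greater than $\tau$, and we keep earlier marks. Marked darts remain abundant under both lemmas. Immediately after a refinement, every unmarked dart has residual capacity at most $\tau$.

\section{Skeletons}\label{sec:skeleton}

A \emph{skeleton} of an embedded network is a cellularly embedded subgraph made of directed paths, called \emph{branches}, which meet only at their endpoints, called \emph{nodes}. A branch may be closed, and $s$ and $t$ must be nodes. The darts of the skeleton are the forward darts of its branches.

We call the faces of the skeleton \emph{regions}, and we reserve the word \emph{face} for faces of the network. Cutting along the skeleton turns each region into a closed disk. A vertex on the boundary of this disk is a \emph{source corner} if both boundary edges leave it, and a \emph{sink corner} if both enter it. A region with $2k$ corners has \emph{order} $k$. The corners divide the boundary into directed paths called \emph{sides}, which alternate between clockwise and counterclockwise.

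\subsection{Regular skeletons}

A skeleton is \emph{regular} if every region of order greater than one has no interior edges and shares each boundary edge with a region of order at most one.

\begin{lemma}\label{lem:regular}
Suppose the infinite darts of a network with $m$ edges and genus $g\ge1$ form a regular skeleton with $O(g)$ branches. Then we can compute a maximum flow in $O(g^{10}m\log^4m)$ time.
\end{lemma}

\begin{proof}
Start with the zero flow, and mark the darts of the skeleton. Let $R$ be the set of nodes. Call $X\subseteq R$ \emph{closed} if $s\in X$, $t\notin X$, and no marked path leads from $X$ to $R\setminus X$. Let $\kappa(X)$ be the minimum capacity of a cut separating $X$ from $R\setminus X$.

We first show that for closed $X$, a maximum flow from $X$ to $R\setminus X$ in any residual network is a planar problem. If both ends of a branch lie in $X$, we may treat all its vertices as sources, because its infinite darts can supply them. If both ends lie outside $X$, we may treat all its vertices as sinks. Call every other branch \emph{open}; it leads from $R\setminus X$ into $X$. Delete the edges of the non-open branches, and split each source and sink (including the nodes) into one leaf per incident edge.

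A directed walk in the skeleton uses at most one open branch, and a closed directed walk uses none. So open branches appear at most twice around each region of order at most one. Gluing these regions along the open branches that they share therefore yields disks and annuli. The modified network is drawn on these pieces, so it is planar.

The algorithm proceeds in rounds. Choose a maximal chain $X_0\subset\dots\subset X_r$ of closed sets. Using marked paths, $s$ reaches all of $X_0$, every node outside $X_r$ reaches $t$, and the nodes of each set $X_i\setminus X_{i-1}$ reach each other. Let $\epsilon=\max_i\kappa(X_i)-\OPT$.

Starting with $h=0$, for $i=0,\dots,r$, add to $h$ a maximum flow from $X_i$ to $R\setminus X_i$ in the residual network of $h$. Step $i$ raises the outflow of $X_i$ to its maximum $\kappa(X_i)$. Later steps cannot lower it, because the nodes of $X_i$ remain sources. Now use marked paths to supply $X_0$ from $s$, to drain $R\setminus X_r$ into $t$, and to collect the outflow of each $X_i\setminus X_{i-1}$ at a single node. That node has outflow $\kappa(X_i)-\kappa(X_{i-1})$, so the resulting pseudoflow has error at most $r\epsilon\le m\epsilon$. Apply Lemma~\ref{lem:repair}, and then refine.

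If the repaired flow is not maximum, then $\epsilon>0$ and $m\tau<\epsilon$. If a set $X_i$ is still closed, then the vertices reachable from it by marked paths define a cut of capacity at most $\OPT+m\tau$. Hence the set maximizing $\kappa(X_i)$ is no longer closed. Each round but the last thus adds a pair to the reachability relation on $R$, so there are $O(g^2)$ rounds. Each takes $O(g^8m\log^4m)$ time.
\end{proof}

\subsection{Centers and spokes}

For the rest of this section, $G$ is a connected undirected graph with positive weights. We assume that $s$ and $t$ have degree one and that all degrees are at most three. Expanding vertices into trees of sufficiently heavy edges enforces this assumption without changing the genus. Our skeletons of $G$ will have no leaves other than $s$ and $t$.

Fix a region $F$. The length of a curve in $F$ is the total weight of the interior edges that it crosses. This defines a distance $\dist$ between faces in $F$. The distance from a corner or a boundary edge is the minimum over its incident faces. If $F$ has order $k\ge2$ and corners $c_1,\dots,c_{2k}$ in cyclic order, its \emph{defect} is
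\[
\delta(F)=\min_o\,\max_i\,\bigl(\dist(c_i,o)+\dist(o,c_{i+2})-\dist(c_i,c_{i+2})\bigr),
\]
where $o$ ranges over the faces in $F$. A minimizing face is a \emph{center}, and we can find one with $2k$ shortest-path computations. If $k=2$, then $\delta(F)=0$, because shortest curves between the two pairs of opposite corners share a face. We set $\delta(F)=0$ when $k\le1$.

\begin{lemma}\label{lem:spokes}
Suppose we have a flow in $G$ and a skeleton with $O(g)$ branches whose darts are abundant. In $O(g^{11}m\log^4m)$ time, we can compute a flow with gap at most $2m\max_F\delta(F)$ for which all abundant darts stay abundant.
\end{lemma}

\begin{proof}
We build a network $G^+$. Make the darts of the skeleton infinite. In each region of order $k\ge2$, draw a small $2k$-gon inside a center $o$, and join its vertices to the corners by disjoint shortest curves, called \emph{spokes}, that follow a shortest-path tree. Subdivide each edge where a spoke crosses it, and give every piece the original weight. Direct the spokes away from source corners and toward sink corners. Direct each polygon edge from the spoke of a source corner to the spoke of a sink corner. All these new darts are infinite, and their reversals have capacity zero.

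The spokes divide the region into an empty polygon and $2k$ \emph{sectors} of order one, so the enlarged skeleton is regular. The new infinite paths only connect corners already connected by a side, so $G^+$ has a finite cut. It has $O(gm)$ edges. By Lemma~\ref{lem:regular}, we can compute a maximum flow $h^+$ in $G^+$ within the stated time. Its value is at least the maximum flow value in $G$.

Fix a region $F$ of order $k\ge2$. For each vertex $v$ on the boundary of the disk, let $b(v)$ be the net flow that $h^+$ sends from $v$ into the interior. For boundary edges $p$ and $q$, let $b(p,q)$ be the sum of $b$ over the clockwise interval from $p$ to $q$. This is the net flow of $h^+$ across any curve from $p$ to $q$. We claim that if $p$ is on a clockwise side and $q$ is on a counterclockwise side, then
\begin{equation}\label{eq:chord}
b(p,q)\le\dist(p,q)+\delta(F).
\end{equation}
It suffices to find a curve from $p$ to $q$ of at most this length that crosses no infinite dart.

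Among shortest curves from $p$ to $q$ that avoid the polygon, choose one with the fewest spoke crossings. Two consecutive crossings cannot involve the same spoke, or we could shortcut alongside it. So the curve crosses successive spokes, and it crosses an odd number of them. If it crosses just one, it does so in the direction of capacity zero, and we are done.

Otherwise it meets the spokes to $c_i$ and $c_{i+2}$, for some $i$, in faces $x$ and $y$. Spokes are shortest curves, so the definition of defect gives $\dist(x,y)\ge\dist(x,o)+\dist(o,y)-\delta(F)$. Hence
\[
\dist(p,o)+\dist(o,q)\le\dist(p,q)+\delta(F).
\]
A shortest curve from $p$ to $o$ can stay in the sector of $p$, by running alongside the first spoke it meets. The same holds for $q$. Joining these two curves through the polygon crosses only darts of capacity zero. This proves~\eqref{eq:chord}.

Now discard the spokes. With one planar flow computation, route as much of the supply vector $b$ as possible within $F$, using the original interior edges and the infinite boundary darts. The unrouted amount is the maximum, over vertex sets $S$ that no boundary dart leaves, of $b(S)$ minus the weight of the interior edges leaving $S$. Each side enters $S$ at most once. So the cut around $S$ consists of closed curves and at most $k$ curves from clockwise edges $p_j$ to counterclockwise edges $q_j$, and $b(S)=\sum_j b(p_j,q_j)$. By~\eqref{eq:chord}, at most $k\,\delta(F)$ is unrouted.

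Substitute these planar flows for the parts of $h^+$ inside the regions. We obtain a pseudoflow in $G$ that exceeds capacity only on darts of the skeleton. The orders of the regions sum to at most $m$, so its error is at most $2m\max_F\delta(F)$. Apply Lemma~\ref{lem:repair}.
\end{proof}

\subsection{Splitting a region}

Suppose we have just refined a flow in $G$, obtaining a flow $f$ and a threshold $\tau$. A curve in a region $F$ is \emph{tight} if it crosses only unmarked darts. One face or side \emph{reaches} another if a tight curve leads from the first to the second. Here a side stands for the faces incident to its edges.

\begin{lemma}\label{lem:hub}
If $F$ has order at least three and every clockwise side reaches every counterclockwise side, then $\delta(F)\le2m\tau$.
\end{lemma}

\begin{proof}
Number the sides cyclically so that the odd sides are clockwise. We repeatedly use the fact that two curves with interleaved endpoints share a face.

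Tight curves from side $1$ to side $4$ and from side $5$ to side $2$ share a face $o$. So sides $1$ and $5$ reach $o$, and $o$ reaches sides $2$ and $4$. A tight curve from side $3$ to side $6$ meets the union of the curves from sides $1$ and $5$ to $o$, so side $3$ reaches $o$. For any other odd $i$, a tight curve from side $i$ to side $2$ meets the union of the curves from sides $1$ and $3$ to $o$. For any other even $j$, a tight curve from side $3$ to side $j$ meets the union of the curves from $o$ to sides $2$ and $4$. Thus there are tight \emph{rays} from every odd side to $o$ and from $o$ to every even side.

Because $f$ is conserved inside the disk $F$, there is a function $\pi$ on its faces such that the flow across any curve from $x$ to $y$ is $\pi(y)-\pi(x)$. This difference is always at most $\dist(x,y)$. If $x$ reaches $y$, it is at least $\dist(x,y)-m\tau$.

A shortest curve from $c_i$ to $c_{i+2}$ separates two adjacent sides from the others, so it meets all the rays belonging to one of these two groups. In particular, it meets an incoming ray in some face $x$ and an outgoing ray in some face $y$. Then
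\[
\dist(x,y)\ge\pi(y)-\pi(x)\ge\dist(x,o)+\dist(o,y)-2m\tau.
\]
So a detour through $o$ lengthens the curve by at most $2m\tau$.
\end{proof}

\begin{lemma}\label{lem:split}
Suppose $F$ has order $k$, and a clockwise side $I$ does not reach a counterclockwise side~$J$. In $O(m)$ time we can find a marked path that splits $F$ into regions of orders $k_1,k_2\le k-1$ with $k_1+k_2\le k+1$.
\end{lemma}

\begin{proof}
Let $A$ be the union of the faces that $I$ reaches. Every vertex of the disk has degree at most three. Hence $A$ is connected, and its outer boundary is a simple cycle that contains $I$ but contains no edge or internal vertex of $J$. Orient this cycle clockwise. Each of its darts in the interior of $F$ is crossed by a curve leaving $A$, so it is marked.

One maximal interior subpath $P$ of the cycle separates $I$ from $J$. It runs clockwise around the new region $F_1$ containing $I$, and counterclockwise around the new region $F_2$ containing $J$. So $k_1$ is the number of old counterclockwise sides with an edge on $F_1$, and these do not include $J$. Likewise, $k_2$ is the number of old clockwise sides with an edge on $F_2$, and these do not include $I$. Finally, at least $k_1-1$ old clockwise sides lie entirely on $F_1$, so $k_2\le k-(k_1-1)$.
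\end{proof}

\subsection{The first skeleton}

Let $G_{\ge\lambda}$ be the component containing $s$ of the subgraph of edges with weight at least $\lambda$, and define $G_{>\lambda}$ similarly. For $g\ge1$, let $\lambda$ be the largest weight for which $G_{\ge\lambda}$ has genus $g$. We can find $\lambda$ by binary search. The graph $G_{>\lambda}$ has smaller genus, whereas $G_{\ge\lambda}$ is cellularly embedded, so its cycles span the $\mathbb Z_2$-homology of the surface.

\begin{lemma}\label{lem:first}
Suppose we are given a maximum flow in $G_{>\lambda}$, taken to be zero if $t\notin G_{>\lambda}$. In $O(g^8m\log^4m)$ time we can compute either a maximum flow in $G$, or a flow and a skeleton of marked darts with $O(g)$ branches.
\end{lemma}

\begin{proof}
Every edge outside $G_{>\lambda}$ that is incident to it has weight at most $\lambda$, so the given flow has gap at most $\min\{m\lambda,\OPT\}$ in $G$. Unless it is maximum, refine it, cancel the cycles in the resulting flow $f$, and only then mark darts. We have $\tau\le\min\{\lambda,\OPT\}/m^3$.

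The flow $f$ is a sum of at most $m$ paths, and the reversal of any path with value greater than $\tau$ is marked. In particular, there is a marked simple path $P$ from $t$ to $s$. Let $K$ consist of the darts on marked walks that start and end on $P$. An edge carrying more than $m\tau$ flow has a dart in $K$. Every other edge of $G_{\ge\lambda}$ is marked in both directions. Since $G_{\ge\lambda}$ is connected and contains $s$, each of its edges has a dart in $K$. Thus the undirected cycles of $K$ span the homology.

We grow a connected subgraph $D\subseteq K$, starting from $P$. While the cycles of $D$ do not span the homology, use a tree-cotree decomposition~\cite{eppstein} to find a $\mathbb Z_2$-cocycle that represents a nonzero cohomology class and vanishes on the edges of $D$. The digraph $K/D$ is strongly connected, so its directed cycles span its cycle space. Hence the cocycle is odd on some simple directed cycle of $K/D$, which we can find in linear time from an in-tree and an out-tree. Add this cycle to $D$. If it is disjoint from $D$, also add a path of $K$ that leads to it from $D$.

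Each step adds $O(1)$ branches. It raises both the number of independent cycles of $D$ and the rank of their homology classes by one. After $2g$ steps, the complement of $D$ is a disk.
\end{proof}

\subsection{Summing up}

\begin{theorem}\label{thm:surface}
Let $G$ be an undirected graph with $n$ vertices and non-negative real edge weights, embedded on an orientable surface of genus $g\ge1$. A maximum $(s,t)$-flow and a minimum $(s,t)$-cut in $G$ can be computed deterministically in $O(g^{13}n\log^4n)$ time.
\end{theorem}

\begin{proof}
We may assume $g\le n$, since otherwise classical algorithms are fast enough. Thus $m=O(n)$. Compute a maximum flow in $G_{>\lambda}$ recursively, using a planar algorithm at genus zero, and apply Lemma~\ref{lem:first}.

Now repeat the following round. Apply Lemma~\ref{lem:spokes}, and stop if the flow is maximum. Otherwise the largest defect $\delta$ is positive, and refining yields a threshold with $2m\tau\le4\delta/m^2<\delta$. A region with defect $\delta$ has order at least three. By Lemma~\ref{lem:hub}, we can split it using Lemma~\ref{lem:split}, which adds at most three branches.

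By induction on $k$, the inequalities in Lemma~\ref{lem:split} imply that a region of order $k$ and its descendants are split at most $\max\{k-2,0\}$ times. So there are $O(g)$ rounds, and the skeleton always has $O(g)$ branches. Each of the at most $g$ levels of recursion therefore takes $O(g^{12}m\log^4m)$ time. A search in the final residual graph gives a minimum cut.
\end{proof}

\section{Local Descent}\label{sec:descent}

From now on, graphs are directed and need not be embedded, and $m$ is sufficiently large. A \emph{circulation} is a real vector on the arcs, with entries of either sign, that is conserved at every vertex. We use the following data structure, called a \emph{solver}.

\begin{theorem}[Chen et al.~{\cite[Definition 3.7 and Theorem 3.8]{cklmp}}]\label{thm:solver}
There is a number $\gamma=m^{o(1)}$, with $\gamma\ge2$, and a deterministic data structure with a step parameter $\eps>0$ that stores a gradient $a_e$ and a length $\lambda_e>0$ for each of $m$ arcs, together with an implicit circulation. Gradients, lengths, and inverse lengths must be polynomially bounded. After $O(\gamma m)$ preprocessing, it supports the following operations in $O(\gamma)$ amortized time.
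\begin{itemize}
\item Update the gradient and length of an arc, or read its flow.
\item Step. This either certifies that $|a^\top C|\le\frac12\sum_e\lambda_e|C_e|$ for every circulation $C$, or adds a circulation $\Delta$ with $\sum_e\lambda_e|\Delta_e|=\eps$ and $a^\top\Delta\le-\eps/\gamma$.
\end{itemize}
Each step also reports some arcs, so that between steps the flow on every arc $e$ is within $\eps/\lambda_e$ of its value when $e$ was last reported or updated.
\end{theorem}

The interface in~\cite{cklmp} lists updates and reads only for arcs that have just been reported. This restriction is inessential: the underlying minimum-ratio cycle structure is fully dynamic, and the flow is kept in link-cut trees, which can report any chosen arc on request. We also need to read the flow that an arc carried at a designated earlier moment. Since the solver is deterministic, we can keep a second copy that pauses at that moment and later replays the operations it missed. All time bounds below are amortized.

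Fix a parameter $\eta\le1/100$ with $1/\eta=m^{o(1)}$, and put
\[
\Lambda=32/\eta^2,\qquad \delta=1/(100\gamma\Lambda),\qquad \eps=\eta\delta/100.
\]
An \emph{objective} is a function $F(z)=c^\top z+\sum_e\phi_e(z_e)$, bounded below on circulations, together with \emph{base lengths} $\ell_e>0$. Each $\phi_e$ is convex, continuously differentiable, and piecewise smooth on an open interval containing $0$, and it tends to infinity at any finite endpoint. We define the \emph{local length} $\lambda_e(z)=\ell_e+\eta|\phi_e'(z)|$, and we require $\phi_e''\le\Lambda\lambda_e^2$.

A solver is \emph{prepared} for $F$ if, for each arc $e$, it stores the gradient $c_e+\phi_e'(\bar z_e)$ and the length $\bar\lambda_e=\lambda_e(\bar z_e)$ at some reference point $\bar z_e$ with $\bar\lambda_e|\bar z_e|\le\delta/10$.

\begin{lemma}\label{lem:descent}
With a prepared solver, we can add to its flow a circulation $W$ in time $(1+\En)m^{o(1)}$, where $\En\ge0$ and the following hold.
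\begin{enumerate}
\item[(a)] $\sum_e\lambda_e^-|W_e|\le3\gamma\En$, where $\lambda_e^-=\inf\{\lambda_e(z):|z|\le|W_e|/\eta\}\ge\ell_e$.
\item[(b)] $|\nabla F(W)^\top C|\le\sum_e\lambda_e(W_e)|C_e|$ for every circulation $C$.
\item[(c)] For every circulation $C$ in the domain of $F$,
\[
F(W)+\En\le F(C)+\sum_e\ell_e|C_e|+3\eta V(C),
\]
where $V(C)=|c^\top C|+\sum_e|\phi_e(C_e)-\phi_e(0)|$.
\end{enumerate}
The algorithm visits only points $z$ with $F(z)\le F(0)$.
\end{lemma}

\begin{proof}
Let $W$ be the circulation added so far. We keep a number $\theta$ that grows from $\eta$ to $1$, and we evaluate gradients at the magnified point $z=W/\theta$.

Let $\widetilde W_e$ be the last value of $W_e$ that was read, or $0$ if there is none. We read every reported arc, so $\bar\lambda_e|\widetilde W_e-W_e|\le3\eps$, even during a step. Whenever $\bar\lambda_e|\widetilde W_e/\theta-\bar z_e|\ge\delta/2$, we \emph{refresh} $e$: we read it, set $\bar z_e=z_e$, and update the solver. The algorithm takes steps as long as it can. When the solver returns a certificate, it stops if $\theta=1$. Otherwise it raises $\theta$ until the next refresh is due or $\theta=1$. A priority queue on the arcs read so far finds that moment.

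We always have $\bar\lambda_e|z_e-\bar z_e|\le\delta$. The function $1/\lambda_e$ is $\Lambda$-Lipschitz, and $\lambda_e$ is unbounded near a finite endpoint. So $z_e$ stays in the domain, $\lambda_e(z_e)$ is within a factor $1.02$ of $\bar\lambda_e$, and the stored gradient differs from the true one by at most $\bar\lambda_e/(50\gamma)$. It follows that each step lowers $P=\theta F(W/\theta)$ by at least $\eps/(2\gamma)$. Define $\En$ to be $\eps/(2\gamma)$ times the number of steps. It also follows that, while $\theta$ grows and at termination,
\begin{equation}\label{eq:stall}
|\nabla F(z)^\top C|\le\sum_e\lambda_e(z_e)|C_e|\quad\text{for every circulation }C.
\end{equation}
This proves (b).

The steps have total stored length $2\gamma\En$. The flow on $e$ traverses the whole interval from $0$ to its final value $W_e$, and while it is in that interval we have $|z_e|\le|W_e|/\eta$. This proves (a).

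For (c), apply~\eqref{eq:stall} to $C'=C/(1+\eta)$. With a suitable choice of sign for each arc,
\begin{align*}
\frac{dP}{d\theta}=F(z)-\nabla F(z)^\top z
&\le c^\top C'+\sum_e\Bigl(\phi_e(z_e)+\phi_e'(z_e)\bigl((1\pm\eta)C'_e-z_e\bigr)+\ell_e|C'_e|\Bigr)\\
&\le c^\top C'+\sum_e\Bigl(\phi_e\bigl((1\pm\eta)C'_e\bigr)+\ell_e|C_e|\Bigr).
\end{align*}
Here $(1\pm\eta)C'_e=(1-\beta_e)C_e$ with $0\le\beta_e\le2\eta$. By convexity, the last expression is at most $F(C)+2\eta V(C)+\sum_e\ell_e|C_e|$. Initially $P=\eta F(0)\le\eta F(C)+\eta V(C)$, and finally $P=F(W)$. Integrating over $\theta$ and subtracting the gains of the steps proves (c). Taking $C=0$ shows that $F(z)\le F(0)$ throughout.

It remains to count refreshes. Let $\xi_e=\int_0^{z_e}\lambda_e$. A step moves the vector $\xi$ by at most $2\eps/\eta\le\delta$ in $\ell_1$ norm. Raising $\theta$ moves every coordinate toward zero, so in total it moves $\xi$ no farther than the steps do. Before each refresh of $e$, the coordinate $\xi_e$ has moved by at least $\delta/3$ since the previous refresh or the start. Hence the number of refreshes is at most a constant times the number of steps, which is $\En m^{o(1)}$.
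\end{proof}

\section{Arbitrary Graphs}\label{sec:general}

We will reduce minimum cuts to the following transshipment problem. Let $H$ be a strongly connected digraph with $m$ arcs, and let $N$ be an integer with $m\le N\le m^{O(1)}$. The arc costs $c_e$ are non-negative multiples of $1/N$ with sum at most $1$. The vertex demands $d_v$ are arbitrary reals with sum zero. For a vector $f$ on the arcs, $\partial f(v)$ denotes inflow minus outflow at $v$.

A potential $y$ gives the arc $u\to v$ the \emph{reduced cost} $c_{uv}+y_v-y_u$. It is \emph{feasible} if all reduced costs are non-negative, and \emph{optimal} if it also minimizes $d^\top y$. By duality, for every optimal potential there is a vector $f^*\ge0$ with $\partial f^*=d$ supported on arcs of reduced cost zero.

Our goal is a \emph{complete set}: a set $Z$ of arcs that have reduced cost zero under every optimal potential, such that every connected component of $(V(H),Z)$ has total demand zero. Up to an additive constant, every optimal potential is a convex combination of optimal potentials with values in $\frac1N\mathbb Z$. For the analysis, fix any one of the latter, and let $r^*$ be its reduced costs. Every arc lies on a directed cycle of cost at most $1$, so $r_e^*\in\{0\}\cup[1/N,1]$.

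\subsection{The barrier}

Put $T=N^5$ and $U=N^{14}$. The algorithm maintains a vector $x$ on the arcs, a scale $\mu\ge0$, and a growing set of \emph{frozen} arcs. The connected components of the spanning subgraph of frozen arcs are \emph{clusters}.

For an unfrozen arc, let $\hat x_e$ be the point of $[1/4,U]$ nearest to $x_e$. For a frozen arc, let $\hat x_e=U$. Define $\psi_e$ on the real line by $\psi_e(U)=0$ and $\psi_e'(x_e)=1/U-1/\hat x_e$. This function is convex, non-increasing, and non-negative. It is a truncated logarithmic barrier on unfrozen arcs, and it vanishes on frozen arcs. Let
\[
\Psi(x)=\sum_e\bigl(r_e^*x_e+\psi_e(x_e)\bigr),\qquad \|z\|_x=\sum_e|z_e|/\hat x_e.
\]
We have $\Psi(0)=O(m\log m)$. As long as $r^*$ vanishes on frozen arcs, every term of $\Psi$ is non-negative. The algorithm does not know $r^*$, but $(r^*)^\top C=c^\top C$ for every circulation $C$. Call $x$ \emph{centered} if $|\nabla\Psi(x)^\top C|\le\eta\|C\|_x$ for every circulation $C$.

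The algorithm runs in phases. Between phases it maintains three invariants.
\begin{enumerate}
\item[(I1)] We have $1/2\le x_e\le2T$ on unfrozen arcs, and $r_e^*=0$ on frozen arcs.
\item[(I2)] Every circulation $C$ satisfies $|c^\top C|\le4\|C\|_x$.
\item[(I3)] Summing over clusters $S$, we have $\sum_S|\partial x(S)-\mu d(S)|\le1$.
\end{enumerate}

\begin{lemma}\label{lem:freeze}
Suppose $x$ is centered, $r^*$ vanishes on frozen arcs, and (I3) holds. Then $x_e\ge1/2$ on unfrozen arcs, and $r_e^*=0$ whenever $x_e\ge T$. After we freeze any set of arcs with $x_e\ge T$, invariants (I2) and (I3) hold, and $\Psi(x)$ has not increased.
\end{lemma}

\begin{proof}
By linear programming duality, there is a potential whose reduced costs $r$ satisfy $|r_e+\psi_e'(x_e)|\le\eta/\hat x_e$. Therefore
\[
(1-\eta)/\hat x_e-1/U\le r_e\le2/\hat x_e.
\]
Summing around a directed cycle gives $r_e\le1+m/U$, so $x_e\ge1/2$ on unfrozen arcs.

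Starting from $\mu f^*$, route the discrepancy in (I3) along directed paths, and then adjust the frozen arcs. We obtain a vector $f$ with $\partial f=\partial x$ that is non-negative on unfrozen arcs and satisfies $(r^*)^\top f\le m$. Decompose $x-f$ into at most $m$ simple cycles that agree with it in sign. A cycle of positive cost has cost between $1/N$ and $1$. Since $r\ge-1/U$, it has a forward arc with $r_e\ge1/(2N^2)$. That arc is unfrozen and has $x_e\le4N^2$, so the cycle carries at most $4N^2$ units. Hence $(r^*)^\top x\le m+4N^3<T/N$. All terms of this sum are non-negative, so $x_e\ge T$ implies $r_e^*=0$.

Before freezing, $|c^\top C|=|r^\top C|\le2\|C\|_x$. Freezing lowers the norm of a unit simple cycle by at most $m/T\le1/(4N)$, whereas a nonzero cycle cost has absolute value at least $1/N$. This gives (I2) for simple cycles, and hence for all circulations. Merging clusters preserves (I3), and freezing only removes non-negative terms from $\Psi$.
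\end{proof}

\subsection{One phase}

A phase doubles $\mu$. It first routes one more copy of the demands $\mu d(S)$, and then centers the result.

Call a cluster \emph{active} if $\mu|d(S)|\ge1/(mU)$, and let $k$ be the number of active clusters. Let $b$ be the demand vector that places $\mu d(S)$ on one representative vertex of each cluster. By (I1) and (I3), we have $\|b\|_1\le5N^6$.

The analysis uses a \emph{guide}: a non-negative vector $p$ on the unfrozen arcs, supported on arcs with $r_e^*=0$, which becomes an acyclic flow meeting the demands $\mu d(S)$ when clusters are contracted. Canceling cycles in $\mu f^*$ shows that a guide exists. The \emph{size} of the phase is
\[
K=1+k+\sum_{e\text{ unfrozen}}p_e/x_e.
\]
Acyclicity gives $p_e\le\|b\|_1$, so $K\le11N^7$. Extend $p$ along spanning trees of frozen arcs so that $\partial p=b$. Then $\|p\|_1\le5N^8$, and so $\|p\|_x\le K$.

Let $J$ be the least integer with $\eta^{-J}\ge N^{21}$, and let $\alpha=4(40\gamma)^J$. We take $1/\eta$ to be a power of two with $\log(1/\eta)\approx A\sqrt{\log m\log\gamma}$, for a large constant $A$. Then $1/\eta=m^{o(1)}$ and $\log\alpha=O(\log\gamma+\sqrt{\log m\log\gamma}/A)$, so
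\begin{equation}\label{eq:eta}
\alpha\gamma\le\eta^{-1/2}.
\end{equation}

We use two solvers for the entire algorithm, one for routing and one for centering. The vector $x$ is the sum of their flows on $H$. At the end of a phase, we read the exact value $\bar x_e$ of every arc that was reported or updated during the phase. We then reset that arc in both solvers, with length $1/\hat{\bar x}_e$, routing gradient $0$, and centering gradient $(c_e+\psi_e'(\bar x_e))/\eta$.

An arc that has not been touched since its last reset has drifted by at most $2\eps\hat{\bar x}_e$. So to prepare a solver for any of the objectives below, it suffices to update the arcs touched earlier in the phase and the arcs whose functions we change explicitly. A phase never examines the rest of the graph.

\begin{lemma}\label{lem:route}
In $Km^{o(1)}$ time we can implicitly compute a vector $\Delta$ such that $\|\Delta\|_x\le\alpha K$, $\|b-\partial\Delta\|_1\le N^{-6}$, and $\Delta_e\ge-x_e/2$ on every unfrozen arc.
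\end{lemma}

\begin{proof}
The graph of the routing solver is $H$ together with an extra vertex that has an \emph{auxiliary} arc to every vertex $v$. We regard this arc as carrying the unmet demand $\zeta_v=b_v-\partial\Delta(v)$, so that the pair $(\Delta,\zeta)$ changes by circulations. Initially $\Delta=0$. Call the representatives of active clusters \emph{terminals}.

Let $B(u)=u^2/(1+4u)$ for $-1/4<u\le0$, and $B(u)=0$ for $u\ge0$. This function is convex, and $B''\le32(1+|B'|)^2$. Let $h(u)=u^2/2$ for $|u|\le1$, and $h(u)=|u|-1/2$ otherwise. Put $\rho_i=N^{-7}\eta^{-i}$.

We perform rounds $i=0,\dots,J-1$. An arc $e$ of $H$ has as its base length $\ell_e$ the length stored at the start of the phase, which is within a factor two of $1/\hat x_e$. An auxiliary arc has base length $\rho_i$ if it enters a terminal, and $U$ otherwise. (Between phases, all auxiliary arcs have length $U$ and gradient $0$.) Round $i$ applies Lemma~\ref{lem:descent} to
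\[
F=\sum_{e\text{ unfrozen}}B(\ell_e\Delta_e)+\sum_{v\text{ terminal}}h(\rho_{i+1}\zeta_v),
\]
viewed as a function of the circulation added in that round. This is a valid objective. Let $Q_i$ be the value, just before round $i$, of
\[
\sum_e\ell_e|\Delta_e|+\sum_{e\text{ unfrozen}}B(\ell_e\Delta_e)+\rho_i\sum_{v\text{ terminal}}|\zeta_v|+U\sum_{v\text{ other}}|\zeta_v|,
\]
and define $Q_J$ in the same way after the last round. Then $Q_0\le2$.

Let $C$ be the circulation that turns $(\Delta,\zeta)$ into $(p,0)$. It has $F(C)=0$, base length at most $Q_i+2K$, and $V(C)=F(0)\le Q_i/\eta$. Part (c) of Lemma~\ref{lem:descent} gives $F(W)+\En\le4Q_i+2K$. Since $F\ge0$ and $|u|\le h(u)+1$, part (a) gives
\[
Q_{i+1}\le Q_i+3\gamma\En+F(W)+k\le20\gamma(Q_i+K).
\]
Thus $Q_i\le\alpha K/2$ for all $i\le J$, which bounds both the running time and $\|\Delta\|_x$. Since $\rho_J\ge U$, we get $\|\zeta\|_1\le\alpha K/U\le N^{-6}$. Since $B$ stays finite, $\Delta_e>-1/(4\ell_e)\ge-x_e/2$ on unfrozen arcs. Finally, $F$ is polynomially bounded at every point visited, and hence so are all gradients and lengths.
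\end{proof}

The next lemma is the heart of the analysis. It says that unless the barrier drops substantially, the guide becomes much shorter.

\begin{lemma}\label{lem:center}
We can implicitly compute a centered vector $x'$ with $\partial x'=\partial(x+\Delta)$ in time $(K+D)m^{o(1)}$, where $D=\Psi(x)-\Psi(x')\ge-K/2$. Moreover, for an absolute constant $c_0$,
\[
\sum_{e\text{ unfrozen}}p_e/\hat x_e'\le c_0\gamma D+K/4+4.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:descent} with base lengths $1/U$ to
\[
F(z)=\frac1\eta\Bigl(c^\top z+\sum_e\psi_e(x_e+\Delta_e+z_e)\Bigr),
\]
and let $x'=x+\Delta+W$. On circulations, $\eta F(z)$ differs from $\Psi(x+\Delta+z)$ by a constant. The local length of an arc is the inverse of the clipped value of $x_e+\Delta_e+z_e$. So $F$ is a valid objective, and part (b) says that $x'$ is centered. The first paragraph of the proof of Lemma~\ref{lem:freeze} gives $x'_e\ge1/2$ on unfrozen arcs.

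Route the demand $\partial\Delta-b$ along directed paths, and add the result to $p$. We obtain $p'\ge p$ with $\partial p'=\partial\Delta$ and $\|p'-p\|_1\le N^{-5}$. The functions $\psi_e$ are non-increasing and $(r^*)^\top p=0$, so $\Psi(x+p')\le\Psi(x)+N^{-5}$.

The circulation $C=p'-\Delta$ has $\|C\|_x\le2\alpha K$. On an unfrozen arc, both $x_e+\Delta_e$ and $x_e+p'_e$ are at least $x_e/2$, and in that range $|\psi_e'|\le2/x_e$. With (I2), this gives $\eta V(C)\le6\|C\|_x$. Part (c) now yields
\begin{equation}\label{eq:work}
0\le\eta\En\le D+40\eta\alpha K.
\end{equation}
The running time and the lower bound on $D$ follow from~\eqref{eq:eta}.

Let $u=x'-x$, and let $L$ be the sum of $p'_e/\hat x'_e$ over unfrozen arcs. Then $\nabla\Psi(x')^\top p'\le1-L$ and $\|p'\|_{x'}\le L+1$. Also $\nabla\Psi(x')^\top u=\sum_eR_e-D$, where
\[
R_e=\psi_e(x_e)-\psi_e(x'_e)+\psi_e'(x'_e)u_e\ge0.
\]
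Applying centeredness to the circulation $p'-u$ gives
\begin{equation}\label{eq:L}
(1-\eta)L\le2+D+\sum_e\bigl(\eta|u_e|/\hat x'_e-R_e\bigr).
\end{equation}
We claim that each summand is at most $O(\eta)\,(|\Delta_e|/\hat x_e+\lambda_e^-|W_e|)$. There are three cases.
\begin{itemize}
\item Suppose $\hat x'_e=U$, as holds for all frozen arcs. The claim follows from $u=\Delta+W$ and $\lambda_e^-\ge1/U$.
\item Suppose $\hat x'_e<U$ and $|u_e|>10\eta x_e$. Put $w=-u_e/x'_e$, so that $|w|\ge4\eta$. Then $R_e=w-\ln(1+w)\ge\min\{w^2,|w|\}/4\ge\eta|w|$, and the summand is not positive.
\item Suppose $\hat x'_e<U$ and $|u_e|\le10\eta x_e$. The summand is at most $2\eta|u_e|/x_e$, which suffices if $|\Delta_e|\ge|u_e|/2$. Otherwise $|u_e|/2\le|W_e|\le15\eta x_e$. Then $x_e+\Delta_e+z\le17x_e$ whenever $|z|\le|W_e|/\eta$, so $\lambda_e^-\ge1/(17x_e)$.
\end{itemize}
By part (a), the sum in~\eqref{eq:L} is at most $O(\eta\alpha K+\eta\gamma\En)$. Using~\eqref{eq:work}, we conclude that $L\le c_0\gamma(D+41\eta\alpha K)+4$ for some constant $c_0$. The lemma follows from~\eqref{eq:eta}.
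\end{proof}

\subsection{Summing up}

\begin{lemma}\label{lem:complete}
A complete set of arcs can be computed deterministically in $m^{1+o(1)}$ time.
\end{lemma}

\begin{proof}
Start with $x=0$ and $\mu=0$, and center $x$ using the objective of Lemma~\ref{lem:center} with $\Delta=0$. By Lemma~\ref{lem:descent}(c) with $C=0$, this takes $m^{1+o(1)}$ time and does not increase $\Psi$. Freeze all arcs with $x_e\ge T$. Then repeat the following steps until every cluster has demand zero.
\begin{enumerate}
\item If no cluster is active, raise $\mu$ until one is.
\item Apply Lemmas~\ref{lem:route} and~\ref{lem:center}, replace $x$ by $x'$, and double $\mu$.
\item Among the arcs touched in this phase, freeze those with $x_e\ge T$. Reset the touched arcs.
\end{enumerate}
We keep the clusters in a union-find structure and in a priority queue ordered by $|d(S)|$.

At most $2m$ clusters ever appear. While the invariants hold, $\mu|d(S)|\le5N^6$, so each cluster is active in $O(\log m)$ phases. Writing $k_j$, $K_j$, and $D_j$ for the quantities in phase $j$, we get $\sum_jk_j=O(m\log m)$. In particular, there are $O(m\log m)$ phases.

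Steps 1 and 2 increase the left side of (I3) by at most $1/U$ and $N^{-6}$, respectively, so (I3) is maintained. An untouched unfrozen arc had value less than $T$ at its last reset, so its value is at most $2T$. Lemma~\ref{lem:freeze} now gives (I1) and (I2). The algorithm does not depend on our choice of $r^*$, so the final frozen set is complete.

The barrier is non-negative, and freezing never increases it. Hence $\sum_jD_j=O(m\log m)$. To bound the sizes, we choose the guides as follows. If step 1 raises $\mu$, as it does in the first phase, then $\|b\|_1\le1/U$, and any guide gives $K\le k+2$. Otherwise we double the previous guide, drop the newly frozen arcs, and cancel cycles in the contracted graph. In either case, Lemma~\ref{lem:center} gives
\[
K_{j+1}\le k_{j+1}+2+2\,(c_0\gamma D_j+K_j/4+4),
\]
where the expression in parentheses is non-negative for every $j$. Summing over all phases yields $\sum_jK_j=O(\gamma m\log m)$. The total time is $\sum_j(K_j+D_j)m^{o(1)}=m^{1+o(1)}$.
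\end{proof}

\begin{theorem}\label{thm:general}
Let $G$ be a directed or undirected graph with $m$ edges and non-negative real edge weights. A minimum $(s,t)$-cut in $G$ can be computed deterministically in $m^{1+o(1)}$ time. A maximum $(s,t)$-flow can be computed in $m^{1+o(1)}$ expected time.
\end{theorem}

\begin{proof}
Replace each undirected edge by two arcs. The graph $H$ has the vertices of $G$, a vertex for each arc of $G$, and a root $o$. For each arc $e=u\to v$ of $G$, it has arcs $u\to e$ and $v\to e$. It also has arcs in both directions between $o$ and every other vertex. From now on, $m$ counts the arcs of $H$. For a parameter $\nu$, define the demands by the identity
\[
d^\top y=\sum_{e=u\to v}w_e(y_e-y_v)-\nu\,(y_s-y_t),
\]
where $w_e$ is the weight of $e$.

To find a cut, let $N=m$ and $\nu>\sum_ew_e$. Give the arcs into $o$ cost $1/N$, and give all other arcs cost zero. A potential with $y_o=0$ is feasible if and only if $0\le y\le1/N$ and $y_e\ge\max\{y_u,y_v\}$ for each $e=u\to v$. So if an optimal potential takes only the values $0$ and $1/N$, the vertices of $G$ with value $1/N$ form the source side of a minimum cut. Let $y^*$ be such a potential.

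Compute a complete set $Z$. Let $Y$ be the set of vertices reachable from the tails of the arcs of $Z$ into $o$, using arcs of $H-o$ and reversals of arcs of $Z-o$. Set $y=1/N$ on $Y$ and $y=0$ elsewhere. Since $y^*=1/N$ on $Y$, no arc of $Z$ leads from $o$ into $Y$. Hence $y$ is feasible and gives every arc of $Z$ reduced cost zero. The difference $y-y^*$ is constant on each component of $Z$, so $d^\top y=d^\top y^*$. Thus $y$ is optimal, and $Y$ determines a minimum cut.

To find a flow, let $\nu$ be the weight of this cut. The vectors $f\ge0$ with $\partial f=d$ that avoid the root correspond exactly to maximum flows in $G$, where the flow on $e=u\to v$ is $f(u\to e)$. We isolate one of them, following Gamarnik, Shah, and Wei~\cite{gsw}. Give the arcs at the root cost $2m^2$, give the others independent uniform costs in $\{1,\dots,2m\}$, and divide all costs by $N=2m^3$. Minimum-cost flows then avoid the root.

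With all other costs fixed, there is at most one cost for a given arc at which some minimum-cost flow uses it and another does not. So with probability at least $1/2$, all minimum-cost flows have the same support, which must be a forest. By strict complementarity, this forest contains every complete set $Z$. The components of $Z$ have demand zero, so the unique vector on the forest with $\partial f=d$ is supported on $Z$, and we can compute it in linear time. We check the result and repeat if it is not a flow.
\end{proof}

\begin{corollary}
A minimum $(s,t)$-cut in a simple directed or undirected graph with $n$ vertices, genus $g$, and non-negative real edge weights can be computed deterministically in $(n+g)^{1+o(1)}$ time.
\end{corollary}

\end{document}
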